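# A real-variable proof of rigidity for critical circle maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of the theorem of de Faria and de Melo that real-analytic cubic critical circle maps with the same rotation number of bounded type are $C^{1+\alpha}$ conjugate. The only dynamical input is the real a priori bounds. The proof combines a translation-invariant quadratic form with a convexity inequality at the critical point. It applies equally to $C^3$ maps with any real critical exponent $\ell\ge3$.

## 1. Introduction

Herman [8] showed that a Diophantine rotation number determines a smooth circle diffeomorphism up to smooth conjugacy. For homeomorphisms with a critical point, the corresponding result in bounded type is due to de Faria and de Melo [4].

**Theorem 1.1.** *Let $f$ and $g$ be real-analytic critical circle maps with cubic critical points and the same irrational rotation number, whose partial quotients are at most $N$. Then $f$ and $g$ are conjugate by a $C^{1+\alpha}$ diffeomorphism, where $0<\alpha<1$ depends only on $N$.*

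The proof in [4] passes through complex bounds, holomorphic pairs, a quasiconformal pull-back argument, and McMullen's theory of deep points and uniform twisting [11]. These give exponential convergence of renormalizations, which the main theorem of [3] converts into smoothness. Yampolsky later proved hyperbolicity of renormalization [18]. Rigidity was extended to $C^3$ maps with odd exponent in [7], and to analytic maps with exponent close to an odd integer in [6]. These works all rest on complex bounds, as does the shorter approach of Avila and Lyubich to the unimodal problem [1].

Our proof stays on the circle and does not use renormalization. We quote only Yoccoz's conjugacy theorem and the real bounds of Herman and Świątek, which are also the starting point of [4]. Since neither analyticity nor integrality of the exponent plays a role, we prove the following statement, which contains Theorem 1.1.

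**Theorem 1.2.** *Let $f$ and $g$ be $C^3$ critical circle maps with the same real exponent $\ell\ge3$ and the same irrational rotation number, whose partial quotients are at most $N$. Then the conjugacy matching their critical points is a $C^{1+\alpha}$ diffeomorphism, where $0<\alpha<1$ depends only on $N$ and $\ell$.*

We know of no earlier proof for general non-integer $\ell$.

Here is the plan. Let $h$ be the conjugacy, and consider
$$G=\log\frac{h(x)-h(y)}{x-y}.$$
In coordinates where $f$ is a rotation, the dynamics translates $G$, so it preserves the formal integral $\iint G\,\partial_1\partial_2G$. A finite-difference version of this invariance is exact, and it gives a conservation law (§4). The contribution of the critical point to this law is positive, and it dominates the mean square deviation of $h$ from linear maps (§5). Hence the sum of these deviations over all scales below $2^{-n}$ is bounded by a boundary term at scale $2^{-n}$. The dynamics bounds that term in turn by the deviations near scale $2^{-n}$ (§6). A series whose tails are controlled in this way decays exponentially (§7).

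Several of the devices are borrowed. The mixed derivative of $\log\frac{f(x)-f(y)}{x-y}$ is the classical two-point Schwarzian; see [13] and [5] for its use in circle dynamics. Herman [9] combined the Schwarzian with $L^2$ estimates for diffeomorphisms of bounded type. Our quadratic form was suggested by the Weil–Petersson geometry of circle homeomorphisms [12], [16]. The telescoping in §4 is that of Young integration [20], the kernel argument in §5 goes back to Schoenberg [14], and §7 is a version of Widman's hole-filling [17]. No theorem from these works is needed.

## 2. Preliminaries

Let $\mathbb T=\mathbb R/\mathbb Z$. We write $|x|$ for the distance from $x$ to $0$, and $|I|$ for the length of an arc $I$. For $z=(s,t)$ we put $|z|=\max(|s|,|t|)$.

A constant is *universal* if it depends only on $N$ and $\ell$. The letters $C,c$ and the symbols $\asymp$, $O(\cdot)$ refer to positive universal constants, and a subscript indicates further dependence. Constants $C'$ may depend on $f$ and $g$, as may the meaning of "$n$ large" and "small arc".

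### Critical circle maps

A *critical circle map of exponent $\ell$* is an orientation-preserving $C^3$ homeomorphism of $\mathbb T$ with a single critical point $c_f$, near which
$$f(x)=f(c_f)+\varphi(x)|\varphi(x)|^{\ell-1}$$
for a local $C^3$ diffeomorphism $\varphi$ with $\varphi(c_f)=0$. The maps of Theorem 1.1 are of this kind, with $\ell=3$.

**Theorem 2.1.** *Let $f$ be a critical circle map of exponent $\ell$ with irrational rotation number $\rho$, and let $q_n$ be the denominators of the convergents of $\rho$.*

*(a) There is an orientation-preserving homeomorphism $\phi$ of $\mathbb T$ with $\phi(0)=c_f$ and $\phi(s+\rho)=f(\phi(s))$.*

*(b) For large $n$, the points $f^j(c_f)$, $0\le j<q_n+q_{n+1}$, cut the circle into arcs such that the ratio of the lengths of adjacent arcs is bounded by a constant depending only on $\ell$.*

Part (a) is due to Yoccoz [19], and part (b) to Herman [10] and Świątek [15]. Proofs of (b) in this form are in [3] for the cubic case and in [2, Theorem A] in general.

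From now on the partial quotients of $\rho$ are at most $N$. Then $q_{n+1}\asymp q_n$ and $|q_n\rho|\asymp1/q_n$, which gives the following familiar fact.

**(2.1)** Any $M\ge2$ consecutive points of an orbit of the rotation by $\rho$ cut $\mathbb T$ into arcs of length $\asymp1/M$.

**Lemma 2.2.** *There is a universal $0<\beta<1$ such that, for small arcs $I\subseteq J$,*
$$c\left(\frac{|I|}{|J|}\right)^{1/\beta}\le\frac{|\phi I|}{|\phi J|}\le C\left(\frac{|I|}{|J|}\right)^{\beta}.\tag{2.2}$$
*The same holds for all arcs, with the same $\beta$ and with constants depending on $f$.*

*Proof.* Take the two halves of a small arc. By (2.1), we can choose $n$ so that each of their images contains an arc of the partition in Theorem 2.1(b), and together they meet boundedly many. The two images therefore have comparable lengths. Repeated bisection of $J$ gives (2.2). For large arcs, only finitely many further bisections are involved. ∎

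### Normalization

Let $f,g$ be as in Theorem 1.2. Conjugate $f$ by a $C^3$ diffeomorphism that equals $\varphi$ near $c_f$ and a translation near $f(c_f)$, and treat $g$ likewise. We may thus assume that both critical points are at $0$, and that
$$f(x)-f(0)=g(x)-g(0)=x|x|^{\ell-1}\quad\text{near }0.\tag{2.3}$$
Let $\phi,\psi$ be given by Theorem 2.1(a) for $f,g$. The conjugacy is $h=\psi\circ\phi^{-1}$. For $z=(s,t)\in\mathbb T^2$ we always write
$$x=\phi(s),\quad y=\phi(t),\quad X=\psi(s),\quad Y=\psi(t).$$
In particular, $dx\,dy$ and $dX\,dY$ are measures on the $z$-torus, and $dz$ is Lebesgue measure. We fix $\gamma=\beta/16$.

## 3. The distortion of the conjugacy

Choose an even function $\mathrm d$ on $\mathbb T$, smooth and positive away from $0$, with $\mathrm d(x)=|x|$ for $|x|\le1/4$. Put
$$G(s,t)=\log\frac{\mathrm d(X-Y)}{\mathrm d(x-y)}.$$
For a small arc $I=[s,t]$ we also write $G(I)=G(s,t)=\log(|\psi I|/|\phi I|)$.

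Fix a large $n_0$. For $m\ge n_0$, let $\eta_m$ be the supremum of $|G(I)-G(J)|$ over arcs $I\subseteq J$ with a common endpoint and $2^{-m-2}\le|I|\le|J|\le2^{-m}$. Our goal is to show that $\eta_m$ decays exponentially. It is convenient to use the slowly varying majorant
$$\omega_n=\max\Big\{2^{-\gamma n},\ \sup_{m\ge n_0}2^{-\gamma|m-n|}\eta_m\Big\}.$$
By (2.2) and the definition,
$$\eta_n\le\omega_n\le C,\qquad\omega_m\le2^{\gamma|m-n|}\omega_n.\tag{3.1}$$

In this section and the next, $n$ is large, $\varepsilon=2^{-n}$ and $\omega=\omega_n$. The estimates involve two further scales $\tau\le\varepsilon\le r$; replacing them by comparable numbers only changes the constants. We assume at first that $r\le r_0$, where $r_0=r_0(f,g)$ is small enough for (2.2) and (2.3) to apply.

**Lemma 3.1.** *(a) If $I\subseteq J$ have lengths in $[\tau,r]$, then $|G(I)-G(J)|\le C\omega(r/\tau)^\gamma$.*

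*(b) If $\tau\le|s-t|\le r$ and $|s-s'|\le\lambda|s-t|$ with $\lambda\le1/2$, then*
$$|G(s,t)-G(s',t)|\le C\omega(r/\tau)^\gamma\lambda^{\beta/2}.$$

*Proof.* (a) Enlarge $I$ to $J$ one endpoint at a time, doubling the length at every step except for at most two shorter steps. Each step costs some $\eta_m\le2^{\gamma|m-n|}\omega$, and each $m$ occurs boundedly often. Sum the geometric series.

(b) We may assume $|s-s'|=\lambda|s-t|$. Let $I$ be the arc between $s$ and $s'$, and let $J$ be the shorter of the arcs joining $t$ to $s$ and to $s'$. We must bound
$$G(I\cup J)-G(J)=\log\Big(1+\frac{|\psi I|}{|\psi J|}\Big)-\log\Big(1+\frac{|\phi I|}{|\phi J|}\Big).$$
Both ratios are at most $C\lambda^\beta$. Their logarithms differ by $G(I)-G(J)$, which is $O(\omega(r/\lambda\tau)^\gamma)$ by (a). The derivative of $\log(1+e^v)$ is at most $e^v$, and the claim follows. ∎

Now define
$$G^+(s,t)=G(s+\rho,t+\rho),\qquad\Gamma=G^+-G,\qquad\delta(s)=G(s,0),$$
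$$H(s,t)=G(s,t)+G^+(s,t)-\tfrac{\ell+1}2\big(\delta(s)+\delta(t)\big).$$
The function $H$ is continuous where $\Delta(z)=\min\{|s|,|t|,|s-t|\}$ is positive.

**Lemma 3.2.** *Suppose $|z|\le r$ and $\Delta(z)\ge\tau$. Then*

*(a) $|H(z)|+|\Gamma(z)-\Gamma(0,\varepsilon)|\le C\omega(r/\tau)^\gamma$;*

*(b) $|H(z)-H(z')|\le C\omega(r/\tau)^\gamma\lambda^{\beta/2}$ whenever $|z-z'|\le\lambda\Delta(z)$ and $\lambda\le1/4$.*

*Proof.* Lemma 3.1 applies to $G^+$ as well as to $G$, and (b) follows by moving one coordinate at a time.

By (2.3), $G^+(0,\varepsilon)=\ell\,G(0,\varepsilon)$. So both expressions in (a) are linear combinations of $G^+(z)-G^+(0,\varepsilon)$ and of the differences between $G(0,\varepsilon)$ and each of $G(z)$, $G(s,0)$, $G(0,t)$. Compare all the arcs involved with $[-r,r]$, using Lemma 3.1(a). ∎

### The two-point Schwarzian

Let
$$S_f(x,y)=\partial_x\partial_y\log\frac{\mathrm d(f(x)-f(y))}{\mathrm d(x-y)}.$$
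Since $f$ is $C^3$, this extends continuously to $\mathbb T^2\setminus\{0\}$. Near the origin, both $S_f$ and $S_g$ equal
$$S(x,y)=\frac{\ell^2|xy|^{\ell-1}}{(x|x|^{\ell-1}-y|y|^{\ell-1})^2}-\frac1{(x-y)^2}.$$
The function $S$ is homogeneous of degree $-2$ and is $C^1$ on $\mathbb R^2\setminus\{0\}$. For $\ell=3$ it is $-(x^2+4xy+y^2)/(x^2+xy+y^2)^2$.

For a function $U$ and a rectangle $B=[s,s']\times[t,t']$, write
$$U[B]=U(s',t')-U(s,t')-U(s',t)+U(s,t).$$
The conjugacy equations give
$$\Gamma=\log\frac{\mathrm d(g(X)-g(Y))}{\mathrm d(X-Y)}-\log\frac{\mathrm d(f(x)-f(y))}{\mathrm d(x-y)}.$$
Hence, for rectangles not containing the origin,
$$\Gamma[B]=-\nu(B),\qquad\text{where}\quad d\nu=S_f(x,y)\,dx\,dy-S_g(X,Y)\,dX\,dY.\tag{3.2}$$

We truncate $\nu$ at scale $\varepsilon$. Fix a smooth non-increasing function $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
$$P_n=\log\phi(2^{-n}),\qquad\chi_n(x)=\chi(\log|x|-P_n),$$
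$$Q_n=\log\psi(2^{-n}),\qquad\tilde\chi_n(X)=\chi(\log|X|-Q_n),$$
and define
$$d\nu_n=\big(1-\chi_n(x)\chi_n(y)\big)S_f\,dx\,dy-\big(1-\tilde\chi_n(X)\tilde\chi_n(Y)\big)S_g\,dX\,dY,$$
$$d\mu_n=\frac{dx\,dy}{(e^{P_n}+|x|+|y|)^2}+\frac{dX\,dY}{(e^{Q_n}+|X|+|Y|)^2}.$$
Thus $\nu_n=\nu$ where $|z|\ge C\varepsilon$.

Divide the torus into the *shells* $\Omega_\varepsilon=\{|z|\le\varepsilon\}$ and $\Omega_r=\{r/2<|z|\le r\}$, for $r=2\varepsilon,4\varepsilon,\dots$. On $\Omega_r$ the denominators in $\mu_n$ are comparable to $\phi(r)^2$ and $\psi(r)^2$. The set $\{\Delta\le\lambda r\}$ is a union of three strips, and applying (2.2) to their slices gives
$$\mu_n\{z\in\Omega_r:\Delta(z)\le\lambda r\}\le C\lambda^\beta\qquad(0<\lambda\le1).\tag{3.3}$$
In particular $\mu_n(\Omega_r)\le C$.

**Lemma 3.3.** *Let $B=I\times J$ be a rectangle with sides at least $\tau$, on which $\varepsilon+|z|\asymp r$. Then*
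$$|\nu_n(B)|\le C\omega(r/\tau)^\gamma\mu_n(B).$$

*Proof.* Rescale $x$ and $X$ so that $\phi(\varepsilon)=\psi(\varepsilon)=1$. By homogeneity of $S$, the two densities in $\nu_n$ become a single function $\Phi$, with
$$|\Phi(w)|\le C(1+|w|)^{-2},\qquad|\nabla\Phi(w)|\le C(1+|w|)^{-3}.$$
The lemma is therefore trivial unless $\vartheta=\omega(r/\tau)^\gamma$ is small.

By Lemma 3.1(a), the rescaled $G$ is $O(\vartheta)$ on all arcs of length at least $\tau$ in $[-Cr,Cr]$. Choose $r'\asymp r$ with $B\subseteq\{|z|\le r'/2\}$. Writing $\psi(s)=|\psi[0,r']|-|\psi[s,r']|$, and likewise for $\phi$, we get
$$|\psi(s)-\phi(s)|\le C\vartheta\,\phi(r')\qquad(|s|\le r'/2).$$
So the affine map from $\phi I\times\phi J$ onto $\psi I\times\psi J$ moves points by $O(\vartheta\phi(r'))$ and has Jacobian $1+O(\vartheta)$. On its domain, $1+|w|\asymp\phi(r')$. Changing variables by this map proves the lemma. ∎

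**Remark 3.4 (large scales).** For $r>r_0$, Lemmas 3.2 and 3.3 and inequality (3.3) hold with $C'$ in place of $C$. Indeed, in that range $\omega(r/\tau)^\gamma\ge r_0^\gamma$. Away from the diagonal $G$ is bounded and $\beta$-Hölder, and near the diagonal Lemma 3.1 applies. Moreover $|\nu_n|\le C'\mu_n$ everywhere.

Finally, (2.2) gives $|G(s,t)|\le C'|s-t|^{-\gamma}$. Hence $G$ and $\delta$ are square integrable and $|H|\le C'\Delta^{-\gamma}$. By (3.3), $\Delta^{-\gamma}$ is $\mu_n$-integrable.

## 4. A conservation law

**Proposition 4.1.** *For large $n$, the number $E_n=\int H\,d\nu_n$ satisfies $|E_n|\le C\omega_n^2$.*

*Proof.* Let $B_k(z)$ be the square of side $2^{-k}$ centered at $z$. For $k\ge n$, put
$$u_k(z)=4^k\nu_n(B_k(z)),\qquad e_k=\int Hu_k\,dz.$$
By Fubini, $e_k$ is the $\nu_n$-integral of the mean of $H$ over $B_k(z)$. These means are bounded by $C'\Delta(z)^{-\gamma}$ and converge to $H(z)$ where $\Delta(z)>0$. Therefore $e_k\to E_n$.

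We shall use Lemma 3.2(a) in averaged form. Take $\tau=\min(\Delta(z),\varepsilon)$ there, and recall that $2\gamma<1$. On any square of side $\asymp2^{-k}$ in $\{|z|\le Cr\}$, we obtain
$$\text{the root mean squares of }H\text{ and }\Gamma-\Gamma(0,\varepsilon)\text{ are at most }C\omega(2^kr)^\gamma.\tag{4.1}$$

**Step I: an exact identity.** The operator $DU(z)=4^nU[B_n(z)]$ is a product of two commuting centered differences. So it is symmetric on $L^2(\mathbb T^2)$. It also commutes with translations, whence
$$\langle G^++G,\,D(G^+-G)\rangle=\langle G^+,DG^+\rangle-\langle G,DG\rangle=0.$$
Since $D$ annihilates functions of one variable, this says that
$$\int H\,D\Gamma\,dz=0.$$

**Step II: the first term.** By Step I, $e_n=\int H(u_n+D\Gamma)\,dz$. By (3.2), the integrand vanishes outside a square $\{|z|\le C\varepsilon\}$. On this square, $|u_n|\le C\omega4^n$ by Lemma 3.3. By (4.1), the root mean squares of $H$ and $D\Gamma$ there are at most $C\omega$ and $C\omega4^n$. The square has area $O(4^{-n})$, so $|e_n|\le C\omega^2$.

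**Step III: the increments.** Let $k>n$. Cutting a square into four gives
$$e_{k-1}-e_k=\frac14\sum_v\int\big(H(z-v)-H(z)\big)u_k(z)\,dz,\qquad v=(\pm2^{-k-1},\pm2^{-k-1}).$$
Consider the contribution of a shell $\Omega_r$, and put $\Lambda=2^kr$. By Lemma 3.3 and Fubini, this contribution is at most
$$C\omega\Lambda^\gamma\max_v\int\Big(\text{mean of }|H(\cdot-v)-H|\text{ over }B_k(z)\Big)\,d\mu_n(z),$$
where the integral is taken over $\Omega_r$ and the adjacent shells.

Where $\Delta(z)\ge10\Lambda^{-1/2}r$, Lemma 3.2(b) bounds the mean by $C\omega\Lambda^{\gamma-\beta/4}$. The remaining points have measure at most $C\Lambda^{-\beta/2}$ by (3.3), and there (4.1) bounds the mean by $C\omega\Lambda^\gamma$. The shell thus contributes at most
$$C\omega^2\Lambda^{2\gamma-\beta/4}=C\omega^2(2^kr)^{-2\gamma}.$$

Sum over $k>n$ and over the shells. Those with $r\le r_0$ give $C\omega^2$. By Remark 3.4, the others give $C'\omega^2\varepsilon^{2\gamma}$, which is less than $\omega^2$ for large $n$. Together with Step II, this proves the proposition. ∎

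## 5. Positivity at the critical point

Near $0$ we use logarithmic coordinates:
$$h(\pm e^p)=\pm e^{h_\pm(p)},\qquad\delta_\pm(p)=h_\pm(p)-p.$$
Thus $\delta_\pm(p)=\delta(s)$ when $\phi(s)=\pm e^p$. Given $A\ge2$, define for large $m$
$$W_m=\log\phi\big([2^{-m},A2^{-m}]\big),\qquad V_m=\iint_{W_m\times W_m}\big(\delta_+(p)-\delta_+(p')\big)^2\,dp\,dp'.$$
The number $V_m$ measures how far $h$ is from a linear map at scale $2^{-m}$, to the right of the critical point.

**Proposition 5.1.** *For each $A$ and all large $n$,*
$$\sum_{m\ge n}V_m\le C_A\Big(\omega_n^2+\liminf_{k\to\infty}\omega_k\Big).$$

We first compute the integrand of $E_n$. Put
$$a(u)=\log\big|\sinh\tfrac u2\,\sinh\tfrac{\ell u}2\big|,\qquad b(u)=\log\big(\cosh\tfrac u2\,\cosh\tfrac{\ell u}2\big),$$
$$\sigma(u)=\frac1{4\sinh^2\frac u2}-\frac{\ell^2}{4\sinh^2\frac{\ell u}2},\qquad\kappa(u)=\frac{\ell^2}{4\cosh^2\frac{\ell u}2}-\frac1{4\cosh^2\frac u2}.$$
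Write $|x|=e^p$, $|y|=e^{p'}$, $u=p-p'$ and $v=\log|X/Y|$. The quantity $|x-y|/(2\sqrt{|xy|})$ equals $|\sinh\frac u2|$ or $\cosh\frac u2$, according to the sign of $xy$. So (2.3) gives, near the origin,
$$HS\,dx\,dy=\begin{cases}-\sigma(u)\,\big(a(v)-a(u)\big)\,dp\,dp',&xy>0,\\ \ \ \kappa(u)\,\big(b(v)-b(u)\big)\,dp\,dp',&xy<0.\end{cases}\tag{5.1}$$

The functions $\sigma$ and $\kappa$ are smooth, even and $O(e^{-|u|})$. Since $\sinh\ell u>\ell\sinh u$ for $u>0$, we have
$$\sigma>0,\qquad\sigma+\kappa=\frac1{\sinh^2u}-\frac{\ell^2}{\sinh^2\ell u}>0.$$
At $u=0$ the values are $(\ell^2-1)/12$ and $(\ell^2-1)/3$. Also $-a''>b''>0$ away from $0$. Hence the function
$$\Psi_u(v)=-\sigma(u)a(v)+\kappa(u)b(v)$$
is convex on each half-line, with
$$\Psi_u''(v)\ge\big(\sigma(u)+\kappa(u)\big)\,b''(v)>0.\tag{5.2}$$
Let $K(u)=\Psi_u'(u)$. This function is odd, and $|K(u)|\le Ce^{-|u|}(1+1/|u|)$.

Let $\zeta\ge0$ be a smooth function of $p$, compactly supported in the range where (5.1) holds. Define
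$$F(h,\zeta)=\iint\zeta(\log|x|)\,\zeta(\log|y|)\,HS\,dx\,dy,$$
$$\mathcal L(h,\zeta)=\sum_\pm\iint\zeta(p)\zeta(p')K(p-p')\big(\delta_\pm(p)-\delta_\pm(p')\big)\,dp\,dp'.$$
The last integral converges because $\delta_\pm$ is Hölder, by (2.2).

**Lemma 5.2.** *We have $F(h,\zeta)\ge\mathcal L(h,\zeta)+c_A\sum V_m$, where the sum is over those $m$ for which $\zeta=1$ on $W_m$.*

*Proof.* We use the Fourier transform
$$\int\frac{\lambda^2e^{i\xi u}}{4\cosh^2(\lambda u/2)}\,du=\frac{\pi\xi}{\sinh(\pi\xi/\lambda)}\qquad(\lambda>0).$$
The right side is positive and increases with $\lambda$. So $\kappa$ and $b''$ have positive Fourier transforms. In particular, $\kappa$ is a positive definite kernel, and
$$b(v)=\frac1{2\pi}\int\frac{1-\cos\xi v}{\xi^2}\,\widehat{b''}(\xi)\,d\xi$$
is a positive combination of the functions $1-\cos\xi v$.

Put $v_{+-}=h_+(p)-h_-(p')$, and similarly for the other pairs of signs. We claim that
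$$\iint\zeta(p)\zeta(p')\kappa(u)\big[b(v_{+-})+b(v_{-+})-b(v_{++})-b(v_{--})\big]\,dp\,dp'\ge0.$$
It suffices to check this with $1-\cos\xi v$ in place of $b(v)$. The bracket is then $\operatorname{Re}\big(Z(p)\overline{Z(p')}\big)$, where $Z=e^{i\xi h_+}-e^{i\xi h_-}$. The claim follows because $\kappa$ is positive definite.

Combining the claim with (5.1), we get
$$F(h,\zeta)\ge\sum_\pm\iint\zeta(p)\zeta(p')\big[\Psi_u(v_{\pm\pm})-\Psi_u(u)\big]\,dp\,dp'.$$
As $h_\pm$ is increasing, $v_{\pm\pm}$ has the sign of $u$. By convexity, the bracket is at least
$$K(u)(v_{\pm\pm}-u)=K(u)\big(\delta_\pm(p)-\delta_\pm(p')\big).$$
On $W_m\times W_m$, both $|u|$ and $|v_{++}|$ are at most $C_A$. There (5.2) gives the additional term $c_A(v_{++}-u)^2$. Each point lies in at most $1+\log_2A$ of the intervals $W_m$, and the lemma follows. ∎

*Proof of Proposition 5.1.* Fix a large $n$, and let $k>n$. Put
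$$\zeta(p)=\chi(p-P_n)-\chi(p-P_k),\qquad\tilde\zeta(q)=\chi(q-Q_n)-\chi(q-Q_k).$$
Exchanging $f$ and $g$ replaces $h$ by $h^{-1}$ and $H$ by $-H$. Lemma 5.2 therefore applies to both parts of $\nu_k-\nu_n$, with the same sign. It remains to control the ends of the cutoffs.

**Step I: comparison with $E_k-E_n$.** We claim that
$$E_k-E_n=F(h,\zeta)+F(h^{-1},\tilde\zeta)+O(\omega_k).\tag{5.3}$$
The weight $\chi_n(x)\chi_n(y)-\chi_k(x)\chi_k(y)$ differs from the weight in $F(h,\zeta)$ by $(\chi_n-\chi_k)(x)\,\chi_k(y)$ and the symmetric term. The same holds in the variables $X,Y$. So the error in (5.3) is at most $C\int|H|\,d\mu_k$, taken over the set where $|z|\le r_0$ and $\Delta(z)\le C2^{-k}$.

Apply Lemma 3.2(a) and (3.3), with $k$ in place of $n$, on the shell $r=2^{i-k}$. Its part where $\Delta\asymp2^{-j}r$ contributes at most $C\omega_k2^{(\gamma-\beta)j}$, and only $j\ge i-C$ occurs. Summing over $j$ and over $i\ge0$ proves (5.3).

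**Step II: the linear terms.** We show that
$$\big|\mathcal L(h,\zeta)+\mathcal L(h^{-1},\tilde\zeta)\big|\le C\omega_n^2+C\omega_k+o(1)\qquad(k\to\infty).\tag{5.4}$$
Put
$$\Theta(p)=2\int_0^\infty K(u)\big(\chi(p-u)-\chi(p+u)\big)\,du.$$
Then $|\Theta(p)|+|\Theta'(p)|\le Ce^{-|p|}$. Since $K$ is odd,
$$\mathcal L(h,\zeta)=\sum_\pm\int\zeta(p)\big[\Theta(p-P_n)-\Theta(p-P_k)\big]\delta_\pm(p)\,dp.$$
Next, Lemma 3.1(a) bounds $|\delta(s)-\delta(2^{-m})|$ by $C\omega_m\max(2^m|s|,2^{-m}/|s|)^\gamma$. Using (2.2) and $\gamma/\beta=1/16$, we can write this, for $q=h_\pm(p)$, as
$$|(q-Q_m)-(p-P_m)|\le C\omega_m\exp\big(\tfrac1{16}\min\{|p-P_m|,|q-Q_m|\}\big).\tag{5.5}$$

Consider first the end at $P_k$. By (5.5) with $m=k$,
$$\int\zeta(p)\Theta(p-P_k)\delta_\pm(p)\,dp=(Q_k-P_k)\int(1-\chi)\Theta\,dp+O(\omega_k)+o(1).$$
Here we used that $|Q_k-P_k|\le C'k$, while $e^{P_k-P_n}$ decays exponentially in $k$. The corresponding integral for $h^{-1}$ has the opposite main term, so the main terms cancel.

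Now consider the end at $P_n$, and put $w=\chi\Theta$. For each sign, the terms coming from $h$ and $h^{-1}$ have a sum that tends, as $k\to\infty$, to
$$\int w(p-P_n)\big(h_\pm(p)-p\big)\,dp+\int w(q-Q_n)\big(h_\pm^{-1}(q)-q\big)\,dq.$$
Translate $p$ and $q$ so that $P_n=Q_n=0$; this changes the two integrals by opposite amounts. Applying Fubini on the region between the graph of $h_\pm$ and the diagonal, we find that their sum is
$$\int dp\int_p^{h_\pm(p)}\big(w(p)-w(q)\big)\,dq.$$
Since $w$ vanishes on $[1,\infty)$, only $p\le C$ contributes.

Let $M(p)=\min\{|p|,|h_\pm(p)|\}$. By (2.2), $M(p)\ge c|p|-C$, and $p$ and $h_\pm(p)$ have opposite signs only when both are $O(1)$. Hence $|w'|\le Ce^{-M(p)}$ between $p$ and $h_\pm(p)$. By (5.5), the inner integral is at most $C\omega_n^2e^{-7M(p)/8}$ in absolute value. Integrating in $p$ gives (5.4).

**Step III: conclusion.** There is an integer $i\le C_A$ such that $\zeta=1$ on $W_m$ whenever $n+i\le m\le k-i$. Lemma 5.2, (5.3), (5.4) and Proposition 4.1 give
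$$c_A\sum_{m=n+i}^{k-i}V_m\le C\omega_n^2+C\omega_k+o(1).$$
Let $k\to\infty$ along a subsequence realizing the lower limit of $\omega_k$. Then replace $n$ by $n-i$ and use (3.1). ∎

## 6. Small distortion everywhere

We now use the dynamics to carry the information from the critical point around the circle.

**Proposition 6.1.** *There is a universal choice of $A$ such that, for large $n$,*
$$\eta_n\le\tfrac12\omega_n+C\sqrt{V_n}.$$

*Proof.* Let $\varepsilon=2^{-n}$ and $\omega=\omega_n$, and let $L$ be a large number to be chosen. Take two distinct arcs as in the definition of $\eta_n$, with common endpoint $s_0$ and other endpoints $t_1,t_2$. Let $I$ be the arc between $t_1$ and $t_2$, and put $J=[s_0,s_0+L\varepsilon]$ and $B=I\times J$. Lemma 3.1(b), applied to the two corners of $B$ that involve $s_0+L\varepsilon$, gives
$$|G(t_1,s_0)-G(t_2,s_0)|\le|G[B]|+C\omega L^{-\beta/4}.\tag{6.1}$$

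**Step I: moving the rectangle.** Put $s_j=s_0+j\rho$, and let $B_j=I_j\times J_j$ be the translate of $B$ by $(j\rho,j\rho)$. By (2.1), we can choose $M\asymp1/(L\varepsilon)$ so that the points $s_j$, $-M\le j<M$, are more than $8L\varepsilon$ apart. At most one of them lies in $[-4L\varepsilon,4L\varepsilon]$. So one of the two blocks $\{-M,\dots,-1\}$ and $\{0,\dots,M-1\}$ contains no such index.

By (2.1) again, this block contains an index $j_*$ with $s_{j_*}\in[4L\varepsilon,C_1L\varepsilon]$, where $C_1$ is universal. Take $A=(C_1+1)L$, so that $B_{j_*}\subseteq[\varepsilon,A\varepsilon]^2$.

Since $G[B_{j+1}]-G[B_j]=\Gamma[B_j]$, equation (3.2) gives
$$|G[B]-G[B_{j_*}]|\le\sum_j|\nu(B_j)|,$$
where $j$ runs over the chosen block. If $L$ is large, then $\nu=\nu_n$ on these rectangles. For $r/2<|s_j|\le r$, Lemma 3.3 with $\tau=|I|\le\varepsilon$ and (2.2) give
$$|\nu(B_j)|\le C\omega\Big(\frac\varepsilon r\Big)^{\beta-\gamma}\left(\frac{|\phi J_j|}{\phi(r)}+\frac{|\psi J_j|}{\psi(r)}\right).$$
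The arcs $J_j$ are disjoint, so for each $r$ the last factor has sum at most $C$. Sum over dyadic $r>4L\varepsilon$, using Remark 3.4 when $r>r_0$. For large $n$ we obtain
$$|G[B]-G[B_{j_*}]|\le C\omega L^{-\beta/2}+C'\omega\varepsilon^{\beta/2}\le C\omega L^{-\beta/4}.\tag{6.2}$$

**Step II: the rectangle near the critical point.** Let $\operatorname{osc}\delta$ be the oscillation of $\delta$ on $[\varepsilon,A\varepsilon]$. At each corner $(s,t)$ of $B_{j_*}$ we have $|s-t|\ge\varepsilon/4$, and
$$e^{G(s,t)-\delta(t)}-1=\big(e^{\delta(s)-\delta(t)}-1\big)\frac x{x-y}.$$
By (2.2), both exponents and the last fraction are bounded in absolute value by $C_L$. Hence $|G(s,t)-\delta(t)|\le C_L\operatorname{osc}\delta$, and therefore
$$|G[B_{j_*}]|\le C_L\operatorname{osc}\delta.\tag{6.3}$$

**Step III: from mean square to oscillation.** Let $0<\lambda\le1/2$. On an arc of length $\lambda\varepsilon$ in $[\varepsilon,A\varepsilon]$, the function $\delta$ varies by at most $C_L\omega\lambda^{\beta/2}$, by Lemma 3.1(b). The image of this arc in $W_n$ has length at least $c_{L,\lambda}$. Given two points, average $\delta_+(p)-\delta_+(p')$ over the images of two such arcs containing them. Cauchy–Schwarz gives
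$$\operatorname{osc}\delta\le C_L\omega\lambda^{\beta/2}+C_{L,\lambda}\sqrt{V_n}.$$
Combining this with (6.1)–(6.3), we have
$$\eta_n\le\big(CL^{-\beta/4}+C_L\lambda^{\beta/2}\big)\omega+C_{L,\lambda}\sqrt{V_n}.$$
Choose first $L$ and then $\lambda$, both universal, so that the coefficient of $\omega$ is at most $1/2$. ∎

## 7. Proof of Theorems 1.1 and 1.2

Fix $A$ as in Proposition 6.1, and let $n_1$ be such that Propositions 5.1 and 6.1 hold for $n\ge n_1$. All sums below are over indices at least $n_1$.

Insert Proposition 6.1 into the definition of $\omega_n$. By (3.1),
$$\omega_n\le C'2^{-\gamma n}+\tfrac12\omega_n+C\sup_{m\ge n_1}2^{-\gamma|m-n|}\sqrt{V_m}.$$
Consequently
$$\omega_n^2\le C'4^{-\gamma n}+C\sum_m4^{-\gamma|m-n|}V_m.\tag{7.1}$$
Since the $\omega_k$ are bounded, Proposition 5.1 shows that $\sum V_m<\infty$. Then (7.1) shows that $\omega_n\to0$. So the lower limit in Proposition 5.1 vanishes, and
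$$\sum_{m\ge n}V_m\le C'4^{-\gamma n}+C\sum_m4^{-\gamma|m-n|}V_m\qquad(n\ge n_1).\tag{7.2}$$

Let $0<\theta\le\gamma$, and for $M\ge n_1$ put
$$T_M=\sum_m2^{\theta\min(m,M)}V_m<\infty.$$
Multiply (7.2) by $2^{\theta n}$ and sum over $n_1\le n\le M$. Since $2^\theta-1\le\theta$, the left side is at least $\theta^{-1}(T_M-C')$. Since $n\le\min(m,M)+|m-n|$, the right side is at most $C'+C_2T_M$, with $C_2$ universal.

Choose $\theta=\min\{\gamma,1/(2C_2)\}$. Then $T_M\le C'$ for all $M$, so $V_m\le C'2^{-\theta m}$. By (7.1),
$$\eta_n\le\omega_n\le C'2^{-\theta n/2}.$$

The chain of arcs in the proof of Lemma 3.1(a) now gives
$$|G(I)-G(J)|\le C'|J|^{\theta/2}$$
for all small arcs $I\subseteq J$. Hence $G(I)$ converges to a finite limit as $I$ shrinks to any one of its points $s$. In other words, $h$ has a positive derivative at $\phi(s)$. Moreover,
$$|\log h'(\phi(s))-G(J)|\le C'|J|^{\theta/2}\qquad(s\in J).$$
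By Lemma 2.2, $|J|\le C'|\phi J|^\beta$. So $\log h'$ is Hölder with the universal exponent $\alpha=\beta\theta/2$, and $h$ is a $C^{1+\alpha}$ diffeomorphism.

The $C^3$ changes of coordinates made in §2 preserve this conclusion. This proves Theorem 1.2, and the case $\ell=3$ gives Theorem 1.1. ∎

## References

1. A. Avila and M. Lyubich, *The full renormalization horseshoe for unimodal maps of higher degree: exponential contraction along hybrid classes*, Publ. Math. IHÉS 114 (2011).
2. G. Estevez, E. de Faria and P. Guarino, *Beau bounds for multicritical circle maps*, Indag. Math. 29 (2018); arXiv:1611.00722.
3. E. de Faria and W. de Melo, *Rigidity of critical circle mappings I*, J. Eur. Math. Soc. 1 (1999), 339–392.
4. E. de Faria and W. de Melo, *Rigidity of critical circle mappings II*, J. Amer. Math. Soc. 13 (2000), 343–370.
5. N. Goncharuk, K. Khanin and Yu. Kudryashov, *Circle homeomorphisms with breaks with no $C^{2-\nu}$ conjugacy*, arXiv:2112.02765.
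6. I. Gorbovickis and M. Yampolsky, *Rigidity, universality, and hyperbolicity of renormalization for critical circle maps with non-integer exponents*, arXiv:1505.00686.
7. P. Guarino and W. de Melo, *Rigidity of smooth critical circle maps*, J. Eur. Math. Soc. 19 (2017), 1729–1783.
8. M. Herman, *Sur la conjugaison différentiable des difféomorphismes du cercle à des rotations*, Publ. Math. IHÉS 49 (1979).
9. M. Herman, *Simple proofs of local conjugacy theorems for diffeomorphisms of the circle with almost every rotation number*, Bol. Soc. Brasil. Mat. 16 (1985).
10. M. Herman, *Conjugaison quasi-symétrique des homéomorphismes du cercle à des rotations*, manuscript, 1988.
11. C. McMullen, *Renormalization and 3-manifolds which fiber over the circle*, Ann. of Math. Studies 142, Princeton, 1996.
12. S. Nag and D. Sullivan, *Teichmüller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle*, Osaka J. Math. 32 (1995).
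13. A. Navas, *Actions de groupes de Kazhdan sur le cercle*, Ann. Sci. École Norm. Sup. 35 (2002).
14. I. J. Schoenberg, *Metric spaces and positive definite functions*, Trans. Amer. Math. Soc. 44 (1938).
15. G. Świątek, *Rational rotation numbers for maps of the circle*, Comm. Math. Phys. 119 (1988), 109–128.
16. L. Takhtajan and L.-P. Teo, *Weil–Petersson metric on the universal Teichmüller space*, Mem. Amer. Math. Soc. 183 (2006).
17. K.-O. Widman, *Hölder continuity of solutions of elliptic systems*, Manuscripta Math. 5 (1971).
18. M. Yampolsky, *Hyperbolicity of renormalization of critical circle maps*, Publ. Math. IHÉS 96 (2002).
19. J.-C. Yoccoz, *Il n'y a pas de contre-exemple de Denjoy analytique*, C. R. Acad. Sci. Paris 298 (1984).
20. L. C. Young, *An inequality of the Hölder type, connected with Stieltjes integration*, Acta Math. 67 (1936).
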